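\documentclass{elsarticle}
\usepackage{amssymb,amsmath}
\newcommand{\av}[1]{\langle #1\rangle}
\newcommand{\eps}{\varepsilon}

\begin{document}

\begin{frontmatter}

\title{Critical chemotactic collapse to all orders}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
A radially symmetric solution of the two-dimensional Keller--Segel model with
supercritical mass collapses at a finite time $t_0$. The width of its core has
been known rigorously only up to a factor $1+o(1)$. We prove a complete
asymptotic expansion of the width for every such solution. The coefficients are
universal and follow from an explicit recursion in the values of the Riemann
zeta function. The initial data enter only through $t_0$ and one time scale.
Universality also holds beyond all logarithmic orders: after a shift of time and
a rescaling, the widths of any two solutions agree up to a relative error
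$O((t_0-t)^\alpha)$ for every $\alpha<1$. The proofs rest on an exact transport
equation for the Laplace transform of the mass function.
\end{abstract}

\end{frontmatter}

\section{Introduction}

Many nonlinear systems become singular by concentrating a conserved quantity at
a point. In the critical dimension this collapse is driven by the small
difference between two competing effects, and its rate contains logarithms.
Corrections to the rate then decay so slowly that the leading term alone is a
poor approximation. Aggregation of cells by chemotaxis \cite{KS} is a basic
example. When the chemoattractant diffuses much faster than the cells, the cell
density $\rho$ and the chemoattractant concentration $c$ obey the reduced
Keller--Segel equation (RKS)
\begin{equation}\label{RKS}
\partial_t\rho=\nabla^2\rho-\nabla\cdot(\rho\nabla c),\qquad \nabla^2c=-\rho .
\end{equation}
The same system governs self-gravitating Brownian particles \cite{SC}.

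By a \emph{collapsing solution} we mean the solution of (\ref{RKS}) in
$\mathbb R^2$, with $\nabla c$ given by the Newton kernel, for any nonnegative,
radially symmetric, integrable initial density of mass $N>8\pi$. It is smooth,
positive and bounded in space for $0<t<t_0$, and $\max\rho\to\infty$ at a finite
time $t_0$ \cite{Wei,BC}. We put $\theta=t_0-t$ and define the width $L(t)$ by
$\rho(0,t)=8/L^2$. Below $\gamma$ is Euler's constant and $\zeta$ is the Riemann
zeta function.

The main result has two parts. The first is the law of collapse to all orders.
\emph{For every collapsing solution the quantity $x=\ln(4\theta/L^2)-2-\gamma$
tends to $+\infty$ as $t\to t_0$, and there is a constant $\theta_*>0$ such that
for every $k\ge1$}
\begin{equation}\label{main}
\begin{split}
&\rho=\frac{8L^2}{(L^2+r^2)^2}\Big[1+O\Big(\frac{xr^2}{\theta}\Big)\Big]
\qquad (r^2\le\theta),\\
&\ln\frac{\theta_*}{\theta}=\frac{x^2}{2}+b\ln x
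+\sum_{j=1}^{k-1}\frac{\beta_j}{x^j}+O(x^{-k}),\qquad b=1+\frac{\pi^2}{6}.
\end{split}
\end{equation}
\emph{The numbers $\beta_j$ do not depend on the solution. They are given by
Eqs.~(\ref{rec}) and (\ref{betaj}) below; in particular}
\begin{equation}\label{beta12}
\beta_1=-\zeta(2)-\zeta(3),\qquad
\beta_2=\tfrac32+\zeta(2)-\tfrac32\zeta(3)+\tfrac34\zeta(4).
\end{equation}
With $X=\sqrt{2\ln(\theta_*/\theta)}$, the case $k=3$ reads
\begin{equation}\label{explicit}
\begin{split}
L=2e^{-\frac{2+\gamma}{2}}\sqrt{\theta}\,\exp\Big\{&-\frac X2+\frac{b\ln X}{2X}
-\frac{\zeta(2)+\zeta(3)}{2X^2}\\
&+\frac{b^2\ln^2X-2b^2\ln X+2\beta_2}{4X^3}+O\Big(\frac{\ln X}{X^4}\Big)\Big\}.
\end{split}
\end{equation}

The second part concerns what lies beyond all terms of (\ref{main}). RKS is
invariant under shifts of time and under the scaling
$\rho\to\nu^2\rho(\nu r,\nu^2t)$, which divides $\theta_*$ by $\nu^2$. Any two
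collapsing solutions can thus be brought to the same $t_0$ and $\theta_*$. Let
$2\pi m(r,t)$ be the mass in the disc of radius $r$. \emph{If two collapsing
solutions have the same $t_0$ and $\theta_*$, then for every $\alpha\in(0,1)$
and all small $\theta$ and $r$}
\begin{equation}\label{univ}
\begin{split}
&L_1/L_2=1+O(\theta^\alpha),\qquad m_1-m_2=O\big((\theta+r^2)^\alpha\big),\\
&\rho_1(r,t_0)-\rho_2(r,t_0)=O(r^{2\alpha-2}).
\end{split}
\end{equation}
So $L/\sqrt{\theta_*}$ is one universal function of $\theta/\theta_*$, up to a
relative error which is a power of $\theta$.

The leading law, in which the braces of (\ref{explicit}) are replaced by
$-\sqrt{s/2}$ with $s=-\ln\theta$, goes back to Herrero and Vel\'azquez
\cite{HV,V}. Lushnikov \cite{L} derived it by a formal expansion in
eigenfunctions, with the error estimate $O(\ln^3s/\sqrt s)$. Stable solutions
with this rate were constructed by Rapha\"el and Schweyer \cite{RS} and, with
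the sharp prefactor and without symmetry, by Collot, Ghoul, Masmoudi and Nguyen
\cite{CGMN}; see also \cite{BDPM}. Mizoguchi \cite{M} proved the leading law for
all radial solutions. These theorems, including the recent classification
\cite{BC}, determine $L$ at best up to a factor $1+o(1)$. By (\ref{explicit})
this factor equals $1+b\ln s/(4\sqrt{2s})+O(s^{-1/2})$. The most accurate formal
result is due to Dyachenko, Lushnikov and Vladimirova \cite{DLV}. They found the
coefficient $b$ and reached an error $O(X^{-2})$ in the exponent. They also
estimated that the leading law becomes accurate only for
$L\lesssim10^{-10000}$. Eq.~(\ref{explicit}) proves their correction and
determines the terms which follow it. We know of no earlier counterpart of
(\ref{univ}). Our results are restricted to radial solutions, and we do not
claim that the series in (\ref{main}) converges.

Our method needs neither a previously constructed collapsing solution nor the
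spectrum of the linearization about the steady state. It starts from an exact
identity for the Laplace transform of $m-4$ in the variable $r^2/4$. Gaussian
moments of $\rho$ were used earlier for blow-up criteria \cite{BZ}. The identity
yields a nonlocal equation for $L$. A closely related equation for
$L\partial_tL$ was used by Buseghin, D\'avila, del Pino and Musso \cite{BDPM},
following \cite{DPW}, to construct particular solutions. Here the equation is
proved for every collapsing solution, with an error smaller than all
logarithmic corrections.

Section \ref{sec:general} establishes monotonicity properties and the Laplace
identity. Section \ref{sec:profile} bounds the distance to the rescaled steady
state. Section \ref{sec:nonlocal} derives the nonlocal equation, and Section
\ref{sec:rate} solves it to obtain (\ref{main}). Section \ref{sec:two} proves
(\ref{univ}). The Appendix verifies the supersolutions.

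\section{General properties of radial collapse}\label{sec:general}

Constants $C$ may depend on the solutions, and $A\asymp B$ means
$C^{-1}B\le A\le CB$. Estimates hold for $t_1\le t<t_0$, or $s\ge s_1$, where
$t_1$ is moved towards $t_0$ finitely many times. We use the maximum principle,
interior estimates and the Harnack inequality for linear parabolic equations
\cite{Lie}. We also use the following Sturm property \cite{An,CP}. Let $g$ be a
radial solution of $g_t=\nabla^2g+b_1rg_r+b_0g$ in a ball of $\mathbb R^d$ of
radius $R$, where $b_0,b_1$ are smooth radial functions, and let $g\ne0$ on the
boundary. Then the number of zeros of $g(\cdot,t)$ in $[0,R]$ is finite after
the initial time, does not increase, and drops across every time at which
$g(0,t)=0$. (The term with $b_1$ is removed by multiplying $g$ by a positive
function.)

Introduce
\[
z=r^2/4,\qquad n=m/2,\qquad u=n-2,\qquad w=n/z,\qquad \lambda=L^2/4 .
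\]
Then $u$ is bounded, $u(0,t)=-2$, $u_z=\rho>0$ and $w(0,t)=2/\lambda$. The mass
equation $m_t=m_{rr}-m_r/r+mm_r/r$ \cite{HV} becomes
\begin{equation}\label{ueq}
u_t=zu_{zz}+(2+u)u_z=G_z,\qquad G=zu_z+u+\tfrac12u^2 .
\end{equation}
It has the steady states $Q_\mu(z)=-2\mu/(\mu+z)$, $\mu>0$. It implies
\begin{equation}\label{Gw}
G_t=zG_{zz}+(1+u)G_z,\qquad w_t=w_{rr}+\frac3rw_r+\frac w2\,rw_r+w^2 .
\end{equation}
The second equation is a radial equation in $\mathbb R^4$. Define the local
scale $\Lambda(z,t)=-u/w=2/w-z$. Then
\begin{equation}\label{Lambda}
u=-\frac{2\Lambda}{\Lambda+z},\qquad \Lambda(0,t)=\lambda,\qquad
G=-\tfrac12n^2\Lambda_z,\qquad \lambda_t=2\Lambda_z(0,t).
\end{equation}
The last relation is $u_t=G_z$ at first order in $z$. Since $u$ is bounded, it
is smooth up to $t=t_0$ for $z>0$, and $\rho$ stays bounded for $z\ge1$. The
strong maximum principle gives $\rho(z,t_0)>0$.

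\emph{The central value controls $w$.} Let $W(t)$ be the maximum of $w$ over
$z\ge0$ and over times in $[t_1,t]$. Then $W\to\infty$, because otherwise
interior estimates would bound $\rho=w+rw_r/2$. The maximum is attained at a
point $(z',t')$ with $z'\le C/W$. Divide $w$ by $W$ and measure $z$ and $t$ in
units of $1/W$. Before the time $t'$, Eq.~(\ref{Gw}) is then a linear equation
for $w$ with locally bounded coefficients. The H\"older estimate and the Harnack
inequality give $w(0,t')\ge W/C$. Hence
\begin{equation}\label{Wbound}
W(t)\le C\max_{t_1\le t'\le t}\frac1{\lambda(t')},\qquad
\liminf_{t\to t_0}\lambda=0 .
\end{equation}

\emph{The flux $G$ is nonnegative.} We have $u(1,t_0)>0$. Otherwise
$u(1/2,t_0)<0$, comparison gives $u\le Q_\mu$ on $[0,1/2]$ near $t_0$ for some
small $\mu$, and $W$ is bounded. So we may assume $u(1,t)>0$ for $t\ge t_1$.

The function $\Lambda(\cdot,t_1)$ has a single zero, which is simple and lies in
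$(0,1)$. It therefore takes each value $\mu\in(0,\mu_0)$ exactly once if $\mu_0$
is small. Apply the Sturm property on $z\le1$ to $w-2/(\mu+z)$, which has the
sign of $\mu-\Lambda$. It shows that $\Lambda(\cdot,t)$ takes the value $\mu$ at
most once for $t>t_1$. It also shows that if $\lambda(t')=\mu$, then
$\Lambda<\mu$ for all $t>t'$. By (\ref{Wbound}), $\lambda$ eventually decreases
to zero and $\Lambda\le\lambda<\mu_0$. Then $\Lambda$ is injective, hence
decreasing, on the interval where $u<0$. By (\ref{Lambda}), $G\ge0$ there. Where
$u\ge0$ we have $G>0$ by definition. Thus
\begin{equation}\label{mono}
G\ge0,\qquad \Lambda_z\le0,\qquad u\ge Q_{\lambda},\qquad
\lambda_t\le0,\qquad w\le C/\lambda .
\end{equation}

\emph{The ratio $f=\lambda/\theta$ decreases to zero.} That collapse is faster
than self-similar is known \cite{Se,M}; we include a proof since we also need
monotonicity. Comparison with $w_t=w^2$ gives $\max_zw\ge1/\theta$, so $f\le C$
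by (\ref{mono}). By scale invariance, $H=(\theta u_t-zu_z)/z$ solves the
linearization of the equation for $w$. We have $H(1,t)\to-\rho(1,t_0)<0$ and
$H(0,t)=\partial_t(2/f)$. By the Sturm property $H(0,t)\ne0$ near $t_0$, so $f$
is eventually monotone.

Suppose that $f\to f_\infty>0$. By (\ref{mono}), the functions
$\theta_kw(\theta_kz,t_0+\theta_kt)$, $t<0$, converge along some sequence
$\theta_k\to0$ to a smooth solution. The limit has bounded $n$, and its $w$
equals $2/(f_\infty|t|)$ at $z=0$. So its $H$ vanishes at $z=0$ for all $t$.
This forces $H\equiv0$: if $H(z',t')\neq0$, the finite number of zeros in
$[0,z']$ would drop at every time near $t'$. The limit is therefore a function
of $\xi=z/|t|$ alone, with $\xi n''+(n-\xi)n'=0$ and $n'(0)>0$. Then
$n'=n'(0)\exp(\xi-\int_0^\xi n\,d\xi/\xi)\to\infty$, which contradicts the
boundedness of $n$. Hence $f\downarrow0$.

From now on we write
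\[
\xi=z/\theta,\qquad \ell=\ln(1/f),\qquad \eps=f\ell,\qquad
\av{g}=\int_0^\infty g\,e^{-\xi}d\xi ,
\]
and regard $f,\ell,\eps$ as functions of $s=-\ln\theta$. Note that
$x=\ell-2-\gamma$ and that $\eps\downarrow0$.

\emph{The Laplace identity.} For $\sigma>0$ put
\[
U(\sigma,\theta)=\int_0^\infty u\,e^{-z/\sigma}dz,\qquad
\Phi(\sigma,\theta)=\frac1{2\sigma}\int_0^\infty u^2e^{-z/\sigma}dz,
\]
where $u$ is taken at the time $t_0-\theta$. Since $G(0,t)=0$, Eq.~(\ref{ueq})
gives $-U_\theta=\sigma^{-1}\int Ge^{-z/\sigma}dz$. Integration by parts gives
$\int(zu_z+u)e^{-z/\sigma}dz=\sigma U_\sigma$. We obtain the exact transport
equation
\begin{equation}\label{transport}
U_\theta+U_\sigma=-\Phi .
\end{equation}
It is a localized form of the virial identity. For the moments
$J=\av u=U(\theta,\theta)/\theta$ and $K=\av{\xi u}=U_\sigma(\theta,\theta)$ it
gives
\begin{equation}\label{JK}
\frac{dJ}{ds}=J+\tfrac12\av{u^2},\qquad
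\frac{dK}{ds}=\theta\Phi_\sigma(\theta,\theta)=\tfrac12\av{(\xi-1)u^2}.
\end{equation}
Because $J$ is bounded,
\begin{equation}\label{Jneg}
J(s)=-\frac12\int_s^\infty e^{s-s'}\av{u^2}\,ds'\le0 .
\end{equation}

\section{Self-similar form of the collapsing solution}\label{sec:profile}

Direct integration gives
\begin{equation}\label{Qav}
\av{Q_\lambda}=-2f\,[\ell-\gamma+O(\eps)] .
\end{equation}
By (\ref{mono}) and (\ref{Jneg}), the positive and negative parts of $u$ satisfy
$\av{u_+}\le\av{u_-}\le C\eps$. As $u$ increases with $\xi$, we get
$|u|\le C\eps$ for $1/4\le\xi\le4$. In the variables $(\xi,s)$ the interior
gradient estimate then gives $G(1,s+1)\le C\eps(s)$.

The function $G\ge0$ solves $G_s=\xi G_{\xi\xi}+(1+u-\xi)G_\xi$. By the Harnack
inequality there is $p>0$ such that $G(1,s')\le e^{p(s''-s')}G(1,s'')$ whenever
$s''\ge s'+1$. Also $\max_IG(\cdot,s')\le C_IG(1,s'+1)$ for every compact
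$I\subset(0,\infty)$. Passing from $s'$ to $s'+1$ and then to $s+2$, we find
\begin{equation}\label{Gmid}
\max_IG(\cdot,s')\le C_I\,\eps(s)e^{p(s-s')},\qquad s_1\le s'\le s .
\end{equation}
Two supersolutions, given in the Appendix, extend this to all $\xi\ge0$:
\begin{equation}\label{Gall}
G(\xi,s')\le C\eps(s)e^{p(s-s')}(1+\xi)^M,\qquad M=p+2 .
\end{equation}

We convert (\ref{Gall}) into a bound for $-\Lambda_z=2G/n^2$. For $z\ge\lambda$
this is immediate, since $n\ge1$ by (\ref{mono}). For $z\le\lambda$ use
$\Gamma=G/z^2$. It solves
$\Gamma_t=z\Gamma_{zz}+(3+zw)\Gamma_z+2w\Gamma$, a radial equation in
$\mathbb R^6$, where the volume element is proportional to $z^2dz$. By
(\ref{mono}) its coefficients are bounded after rescaling the cylinder
$z\le2\lambda(t)$, $t-\lambda(t)\le t'\le t$ to unit size. The local maximum
estimate in this cylinder gives
$\Gamma\le C\lambda^{-4}\iint G\,dz\,dt'\le C\eps/\lambda^2$ for $z\le\lambda$.
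There $-\Lambda_z=2\Gamma/w^2$ and $w\ge1/\lambda$. Using also (\ref{Lambda})
and $\lambda_t=f'-f$, we conclude that
\begin{equation}\label{Lip}
0\le-\Lambda_z\le C\eps(1+\xi)^M,\qquad 0\le-f'(s)\le Cf\ell .
\end{equation}
Since $\rho=2(\Lambda-z\Lambda_z)/(\Lambda+z)^2$ and $\eps z=\lambda\ell\xi$,
this proves the first line of (\ref{main}). It also bounds the remainder
$v=u-Q_\lambda=n(\lambda-\Lambda)/(\lambda+z)$:
\begin{equation}\label{vbound}
0\le v\le C\eps(1+\xi)^M\frac{z}{\lambda+z}.
\end{equation}

Let $0<\sigma\le\theta$. Then $\xi\le z/\sigma$. Also
$\eps\sigma\le\lambda\ln(1+\sigma/\lambda)$, because $y^{-1}\ln(1+y)$ is
decreasing. From $|u^2-Q_\lambda^2|\le2|Q_\lambda|v+v^2$ we obtain
\begin{equation}\label{square}
\int_0^\infty|u^2-Q_\lambda^2|\Big(\frac z\sigma\Big)^je^{-z/\sigma}dz
\le C\eps\lambda\ln\Big(1+\frac\sigma\lambda\Big),\qquad j=0,1,2 .
\end{equation}
For $\theta/2\le\sigma\le\theta$ one has
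$\int Q_\lambda^2(z/\sigma)^je^{-z/\sigma}dz=4\lambda\delta_{j0}+O(\lambda\eps)$.
Therefore
\begin{equation}\label{Phiout}
\partial_\sigma^j\Big[\Phi(\sigma,\theta)-\frac{2\lambda}{\sigma}\Big]
=O(f^2\ell^2\theta^{-j}),\qquad \frac\theta2\le\sigma\le\theta,\quad j=0,1,2 .
\end{equation}

We can now show that $f$ varies slowly. Eqs.~(\ref{JK}) and (\ref{Phiout}) give
$K'=-2f[1+O(f\ell^2)]$, while (\ref{vbound}) gives $K=\av{\xi v}+O(f)=O(\eps)$.
Hence
\begin{equation}\label{KY}
K=2Y\,[1+O(f\ell^2)],\qquad Y(s)=\int_s^\infty f\,ds' .
\end{equation}
Since $\av{u^2}\le Cf$ and $f$ decreases, (\ref{Jneg}) gives $J=O(f)$. By
(\ref{Qav}), $\av v=2\eps+O(f)$. As $0\le v\le C\eps$ for $\xi\le1$, a small
fixed neighborhood of $\xi=0$ contributes less than half of $\av v$. Thus
$\av{\xi v}\ge\eps/C$, and $Y\asymp f\ell$.

It follows that $\ln(1/Y)\sim\ell$ and $(\ln(1/Y))'\asymp1/\ell$. Moreover
$f\asymp Y/\ln(1/Y)$, and the latter function has logarithmic derivative
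$O(1/\ell)$. Extend $f$ by a constant to $s<s_1$. Then, for large $s$,
\begin{equation}\label{slow}
\begin{split}
&Y\asymp f\ell,\qquad \ell\asymp\sqrt s,\qquad
f(s+h)\asymp f(s)\quad(|h|\le\ell),\\
&f(s-h)\le Ce^{h/4}f(s)\quad(h\ge0).
\end{split}
\end{equation}

\section{Nonlocal equation for the width}\label{sec:nonlocal}

In this section we prove that
\begin{equation}\label{nonlocal}
(\ell-\gamma)f+\mathcal Af-Y=O(f^2\ell^3),
\end{equation}
where
\begin{equation}\label{Adef}
\mathcal Af(s)=\int_0^\infty\frac{f(s-h)-f(s)}{e^h-1}\,dh
-\int_0^\infty f(s+h)e^{-h}dh .
\end{equation}

Let $\theta_1=t_0-t_1$. Integrate (\ref{transport}) along the characteristic
$\sigma=\theta'-\theta$. Since $|U|\le C\sigma$, the end $\sigma=0$ contributes
nothing, and
\[
F(\theta):=-U(\theta_1-\theta,\theta_1)
=\int_\theta^{\theta_1}\Phi(\theta'-\theta,\theta')\,d\theta',
\qquad0\le\theta<\theta_1 .
\]
The function $F$ involves the solution only at the time $t_1$, so it is smooth
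at $\theta=0$. By (\ref{JK}) and $K(\infty)=0$,
\[
F'(0)=K(s_1)=-\int_0^{\theta_1}\Phi_\sigma(\theta',\theta')\,d\theta' .
\]
Taylor's formula $F(\theta)-F(0)-\theta F'(0)=O(\theta^2)$ therefore reads
$I_1+I_2+I_3=O(\theta^2)$, with
\begin{align*}
I_1&=\int_{2\theta}^{\theta_1}\big[\Phi(\theta'-\theta,\theta')
-\Phi(\theta',\theta')+\theta\Phi_\sigma(\theta',\theta')\big]d\theta',\\
I_2&=-\int_0^{2\theta}\big[\Phi(\theta',\theta')
-\theta\Phi_\sigma(\theta',\theta')\big]d\theta',\qquad
I_3=\int_0^\theta\Phi(\sigma,\theta+\sigma)\,d\sigma .
\end{align*}
Put $\theta'=q\theta$, and let the subscript $q$ denote evaluation at $s-\ln q$.
In $I_1$ and $I_2$ we replace $\Phi$ by $2\lambda_q/\sigma=2q\theta f_q/\sigma$.
By (\ref{Phiout}) and (\ref{slow}), the errors in $I_1/\theta$ and $I_2/\theta$
are at most
\[
C\int_2^\infty f_q^2\ell_q^2\frac{dq}{q^2}\le Cf^2\ell^2,\qquad
C\int_0^2f_q^2\ell_q^2\frac{dq}q\le Cf\ell^2Y\le Cf^2\ell^3 .
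\]
Extending the $q$-integral in $I_1/\theta$ to infinity costs $O(\theta)$, and
$\theta=o(f^2)$ by (\ref{slow}). Thus
\begin{equation}\label{I12}
\frac{I_1+I_2}{2\theta}=\int_2^\infty\frac{f_q\,dq}{q(q-1)}
-\int_0^2f_q\Big(1+\frac1q\Big)dq+O(f^2\ell^3).
\end{equation}

The integral $I_3$ reaches the core. Let $\Phi^0(\sigma,\mu)$ be the function
$\Phi$ computed for the steady state $Q_\mu$. Then
\[
\Big|\partial_\mu\Phi^0-\frac2\sigma\Big|
=\frac1\sigma\int_0^\infty\frac{4\mu z}{(\mu+z)^3}(1-e^{-z/\sigma})\,dz
\le\frac{C\mu}{\sigma^2}\ln\Big(1+\frac\sigma\mu\Big).
\]
For $q=1+\sigma/\theta\in[1,2]$ we have $\lambda_q\asymp\lambda$ and, by
(\ref{Lip}), $|\lambda_q-\lambda|\le C\eps\sigma$. Together with (\ref{square})
this gives
\[
\Phi(\sigma,\theta+\sigma)=\Phi^0(\sigma,\lambda)
+\frac{2(\lambda_q-\lambda)}{\sigma}
+O\Big(\frac{\eps\lambda}{\sigma}\ln\Big(1+\frac\sigma\lambda\Big)\Big).
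\]
The error integrates to $O(\eps\lambda\ell^2)=O(\theta f^2\ell^3)$.
Eq.~(\ref{transport}), applied to the steady state itself, gives
$\int_0^\theta\Phi^0d\sigma=-\theta\av{Q_\lambda}$. By (\ref{Qav}),
\begin{equation}\label{I3}
\frac{I_3}{2\theta}=(\ell-\gamma)f+\int_1^2\frac{qf_q-f}{q-1}\,dq+O(f^2\ell^3).
\end{equation}
Add (\ref{I12}) and (\ref{I3}), using
\[
\frac{qf_q-f}{q-1}-f_q\Big(1+\frac1q\Big)=\frac{f_q-f}{q(q-1)}-\frac fq,\qquad
\int_1^2\frac{dq}q=\int_2^\infty\frac{dq}{q(q-1)} .
\]
The result is
\[
(\ell-\gamma)f+\int_1^\infty\frac{f_q-f}{q(q-1)}\,dq
-\int_0^1f_q\Big(1+\frac1q\Big)dq=O(f^2\ell^3),
\]
and the substitutions $q=e^{\pm h}$ turn it into (\ref{nonlocal}).

Evaluating the integrals on exponentials shows that the left side of
(\ref{nonlocal}) is symbolically $[\ell-2\gamma-\psi(\partial_s-1)]f$, where
$\psi$ is the digamma function. The same function occurs in the eigenvalue
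relation of Ref.~\cite{DLOS}.

\section{Blow-up rate to all orders}\label{sec:rate}

We first construct approximate solutions of (\ref{nonlocal}) and then show that
$f$ follows them. Since $\int_0^\infty h^j(e^h-1)^{-1}dh=j!\,\zeta(j+1)$, the
Taylor expansion of (\ref{Adef}) is $\mathcal A=-1+\sum_{j\ge1}A_j\partial_s^j$
with $A_j=(-1)^j\zeta(j+1)-1$. Define a formal series
$Z=\sum_{j\ge1}Z_jx^{-j}$ by
\begin{equation}\label{rec}
Z=\sum_{j\ge1}A_j\,e^{x}\Big(\frac1S\frac d{dx}\Big)^je^{-x},\qquad
S=x+Z-\frac{dZ}{dx}.
\end{equation}
The $j$th term on the right starts with $x^{-j}$, and the coefficient of
$x^{-i}$ on the right involves only $Z_1,\dots,Z_{i-2}$. So (\ref{rec})
determines all $Z_j$ recursively. With $\kappa=1/S$, its first terms are
\[
Z=(1+\zeta(2))\kappa+(\zeta(3)-1)(\kappa^2-\kappa\kappa_x)
+(1+\zeta(4))\kappa^3+O(x^{-4}).
\]
Here $\kappa=x^{-1}-Z_1x^{-3}+O(x^{-4})$, so that
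\begin{equation}\label{Z123}
Z_1=b,\qquad Z_2=\zeta(3)-1,\qquad Z_3=\zeta(3)+\zeta(4)-b^2 .
\end{equation}

Fix $k\ge1$. Let $Z^{(k)}$ be the sum of the first $k$ terms of $Z$, and let
$S^{(k)}=x+Z^{(k)}-dZ^{(k)}/dx$. Let $x_*(s)\to+\infty$ solve
$x_*'=1/S^{(k)}(x_*)$. Put $\ell_*=x_*+2+\gamma$ and $f_*=e^{-\ell_*}$, extended
by constants for small $s$. Differentiation shows that
\[
Y_*:=\int_s^\infty f_*\,ds'=\big[x_*+1+Z^{(k)}(x_*)\big]f_* .
\]
The function $f_*$ satisfies (\ref{slow}), and its $j$th derivative is
$O(f_*\ell_*^{-j})$. In (\ref{Adef}) we use Taylor's formula for $h\le\ell_*$
and (\ref{slow}) for $h>\ell_*$. By (\ref{rec}),
\begin{equation}\label{approx}
(\ell_*-\gamma)f_*+\mathcal Af_*-Y_*=O(f_*\ell_*^{-k-1}).
\end{equation}

We compare $f$ and $f_*$ at equal values of $Y$, which removes the freedom of
shifting $s$. Define $\varphi(s)$ by $Y_*(\varphi(s))=Y(s)$, and $\eta(s)$ by
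\[
1+\eta(s)=\varphi'(s)=\frac{f(s)}{f_*(\varphi(s))}.
\]
Since $Y\asymp f\ell$ and $Y_*\asymp f_*\ell_*$, we have $1+\eta\asymp1$.
Subtract (\ref{approx}) at $\varphi(s)$ from (\ref{nonlocal}) at $s$. The terms
$Y$ and $Y_*$ cancel, and $\ell_*=\ell+\ln(1+\eta)$. We get
\begin{equation}\label{etaeq}
f_*(\varphi(s))\,\eta\,[\ell+O(1)]=-\mathcal A\Theta(0)+O(f\ell^{-k-1}),
\end{equation}
where $\Theta(h)=f(s+h)-f_*(\varphi(s)+h)$.

Suppose that $\eta=O(\ell^{-j})$ for some real $j\ge0$; this is true for $j=0$.
For $|h|\le\ell$ we then have $|\varphi(s+h)-\varphi(s)-h|\le C\ell^{1-j}$.
Write
\[
\Theta(h)=\eta(s+h)f_*(\varphi(s+h))
+\big[f_*(\varphi(s+h))-f_*(\varphi(s)+h)\big].
\]
Since $f_*'=O(f_*/\ell_*)$, this gives $|\Theta(h)|\le Cf\ell^{-j}$ for
$|h|\le\ell$. By (\ref{Lip}) we also have $|\Theta(h)-\Theta(0)|\le Cf\ell|h|$
for $|h|\le1$. Split the integrals (\ref{Adef}) at $h=\ell^{-j-1}$ and $h=\ell$.
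The three parts are $O(f\ell^{-j})$, $O(f\ell^{-j}\ln\ell)$ and, by
(\ref{slow}), $O(fe^{-\ell/2})$. Eq.~(\ref{etaeq}) now gives
\[
\eta=O\big(\ell^{-j-1}\ln\ell+\ell^{-k-2}\big).
\]
After finitely many repetitions, $\eta=O(\ell^{-k-2})$.

Because $\ell\asymp\sqrt s$, integration gives
$\varphi(s)=s+\mathrm{const}+O(\ell^{-k})$. Also
$x(s)=x_*(\varphi(s))+O(\ell^{-k-2})$, and a primitive of $S^{(k)}$ evaluated at
$x_*(\varphi)$ equals $\varphi+\mathrm{const}$. Hence
\begin{equation}\label{betaj}
s+\mathrm{const}=\frac{x^2}2+b\ln x+\sum_{j=1}^{k-1}\frac{\beta_j}{x^j}
+O(x^{-k}),\qquad \beta_j=-Z_j-\frac{Z_{j+1}}j .
\end{equation}
The constant is the limit of $x^2/2+b\ln x-s$, so it does not depend on $k$. We
call it $\ln\theta_*$. This proves (\ref{main}), and (\ref{Z123}) gives
(\ref{beta12}). Solving (\ref{main}) for $x$ by iteration gives
\[
x=X-\frac{b\ln X}X-\frac{\beta_1}{X^2}
-\frac{b^2\ln^2X-2b^2\ln X+2\beta_2}{2X^3}+O\Big(\frac{\ln X}{X^4}\Big),
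\]
which is (\ref{explicit}).

\section{Universality beyond all orders}\label{sec:two}

Let $u_1,u_2$ have the same $t_0$ and $\theta_*$, and fix $\alpha\in(0,1)$. Far
from the core their difference has a growing mode, which moves $t_0$, and a
neutral mode, which moves $\theta_*$. We remove the neutral mode at a late time
$s_*$ by a small rescaling, prove an estimate uniform in $s_*$, and let
$s_*\to\infty$.

By (\ref{main}) and (\ref{KY}), both $f_1/f_2$ and $K_1/K_2$ are
$1+O(\ell^{-2})$. Also $-K_2'/K_2\asymp1/\ell$. So for large $s_*$ there is $d$
with $K_2(s_*+d)=K_1(s_*)$, and $d\to0$ as $s_*\to\infty$. In the variables
$(\xi,s)$ a rescaling is a shift of $s$. Put
\[
D=\int_0^\xi\big[u_1(\xi',s)-u_2(\xi',s+d)\big]d\xi',\qquad
\bar u=\tfrac12\big[u_1(\xi,s)+u_2(\xi,s+d)\big].
\]
Then $|D|\le C\xi$, and (\ref{ueq}) gives the linear equation
\begin{equation}\label{Deq}
\mathcal PD:=D_s-\xi D_{\xi\xi}-(1+\bar u-\xi)D_\xi-D=0 .
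\end{equation}
The constants below, and $s_1$, are independent of $s_*$. Introduce the weight
\[
\omega(s)=e^{-\alpha s}\quad(s\le s_*),\qquad
\omega(s)=e^{-\alpha s_*+(s-s_*)/2}\quad(s\ge s_*).
\]
Let $\mathcal M<\infty$ be $1$ plus the supremum of $|D|/\omega$ over $s\ge s_1$
and $\xi_0\le\xi\le\xi_1$. The numbers $0<\xi_0<\xi_1$ are fixed in the
Appendix, where we show that
\begin{equation}\label{Dbound}
\begin{split}
&|D|\le C\mathcal M\,\omega\,(1+\xi)^2\min\{1,s^{-1/2}B(y)\},\\
&B(y)=\ln(1+y)-\frac y{1+y},\qquad y=\frac{\xi}{\tilde f},\qquad
\tilde f=0.9f_1 .
\end{split}
\end{equation}

The amplitudes of the two modes are $D_0=\av D=J_1(s)-J_2(s+d)$ and
$D_1=\av{(\xi-1)D}=K_1(s)-K_2(s+d)$. By (\ref{JK}),
\begin{equation}\label{ampl}
D_0'=D_0+\av{\bar uD_\xi},\qquad D_1'=\av{(\xi-1)\bar uD_\xi}.
\end{equation}
For $\phi=1$ or $\phi=\xi-1$ we have
$\av{\phi\bar uD_\xi}=\av{(\phi-\phi_\xi)\bar uD}-\av{\phi\bar u_\xi D}$.
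Eq.~(\ref{vbound}) gives $|\bar u|\le C(1+y)^{-1}+C\eps(1+\xi)^M$, so the first
term is $O(\mathcal M\omega\eps)$. Since $\bar u_\xi\ge0$, the modulus of the
second term is at most $C\mathcal M\omega s^{-1/2}$ times
\[
\av{\bar u_\xi B\,(1+\xi)^3}
=-\int_0^\infty\bar u\,\partial_\xi\big[B\,(1+\xi)^3e^{-\xi}\big]d\xi
\le C\int_0^\infty\frac{B'(y)}{1+y}\,dy+C\eps\ell\le C .
\]
Both forcing terms in (\ref{ampl}) are thus $O(\mathcal M\omega s^{-1/2})$.
Integrate the first equation from $s=\infty$, using that $D_0$ is bounded.
Integrate the second from $s_*$, where $D_1=0$. This gives
\begin{equation}\label{modes}
|D_0|+|D_1|\le C\mathcal M\,\omega\,\min(s,s_*)^{-1/2}.
\end{equation}

We claim that $\mathcal M$ stays bounded as $s_*\to\infty$. The argument is by
compactness and a Liouville property, as is usual for such estimates (see e.g.\
\cite{DPW}). Suppose that $\mathcal M\to\infty$ along a sequence
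$s_*\to\infty$. Choose points $(\hat\xi,\hat s)$ with
$\hat\xi\in[\xi_0,\xi_1]$ at which $|D|\ge\mathcal M\omega/2$. Since
$|D|\le C\xi$ and $\omega\ge e^{-\alpha s}$, we have $\hat s\to\infty$. By
(\ref{Dbound}), the functions $D(\xi,\hat s+s)/(\mathcal M\omega(\hat s))$ are
bounded by $Ce^{\alpha|s|}(1+\xi)^2$ for $s\le0$. Moreover $\bar u\to0$ on
compact subsets of $\xi>0$. So a subsequence converges locally uniformly in
$\xi>0$, $s\le0$ to a solution of
\[
\hat D_s=\xi\hat D_{\xi\xi}+(1-\xi)\hat D_\xi+\hat D,\qquad
|\hat D|\le Ce^{\alpha|s|}(1+\xi)^2,\qquad \hat D(\cdot,0)\not\equiv0 .
\]
This is a radial parabolic equation in $\mathbb R^2$ with radius $2\sqrt\xi$.
Since $\hat D$ is locally bounded, the origin is a removable singularity. The
coefficient of the $j$th Laguerre polynomial in $\hat D$ is therefore
proportional to $e^{(1-j)s}$. For $j\ge2$ it vanishes by the bound as
$s\to-\infty$, because $\alpha<1$. For $j=0,1$ it vanishes by (\ref{modes}) and
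dominated convergence. The Laguerre polynomials are complete in
$L^2(e^{-\xi}d\xi)$, so $\hat D(\cdot,0)\equiv0$. This contradiction proves the
claim.

Letting $s_*\to\infty$, we obtain (\ref{Dbound}) with $d=0$,
$\omega=\theta^\alpha$ and a constant $\mathcal M$. Put
$E(z,t)=\theta D=\int_0^z(u_1-u_2)\,dz$. As $z\to0$ we have
$E=(1/\lambda_1-1/\lambda_2)z^2+O(z^3)$, while $B\le y^2/2$. Hence
\begin{equation}\label{ratio}
|\lambda_1/\lambda_2-1|\le C\theta^\alpha/f_1 .
\end{equation}
The function $E$ solves $E_t=zE_{zz}+(1+\bar u)E_z$. For a large constant $A$,
the function $z^{1+\alpha}-A\theta z^\alpha$ is a supersolution of this equation
in $z\ge2A\theta$, and it is at least $z^{1+\alpha}/2$ there. Comparison, with
(\ref{Dbound}) for $z\le2A\theta$ and $|E|\le Cz$ at $t_1$ and at infinity,
gives $|E|\le C(z+\theta)^{1+\alpha}$ everywhere. For $z\le2\theta$,
(\ref{Dbound}) and $B\le y$ also give $|E|\le Cz\theta^\alpha/f_1$. Interior
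estimates in the cylinders $z/2<z'<2z$, $t-z<t'\le t$ now yield, for small $z$,
\[
|E_z|+z|E_{zz}|\le Cz^\alpha\quad(z\ge\theta),\qquad
|E_z|\le C\theta^\alpha/f_1\quad(z\le\theta).
\]
Here $E_z=(m_1-m_2)/2$ and $E_{zz}=\rho_1-\rho_2$. By (\ref{slow}),
$1/f_1=\theta^{-o(1)}$. Since $\alpha<1$ was arbitrary, these bounds and
(\ref{ratio}) prove (\ref{univ}).

\appendix
\section{Supersolutions}

\emph{Proof of (\ref{Gall}).} Fix $s$ and put $a(s')=\eps(s)e^{p(s-s')}$ for
$s_1\le s'\le s$. Since $G(\cdot,s_1)\not\equiv0$, Eq.~(\ref{Gmid}) bounds
$a(s_1)$ from below uniformly in $s$. Using $zn_z=G+n-n^2/2$, one finds that
$P=G/n\ge0$ solves
\[
P_{s'}=\xi P_{\xi\xi}+(1+2P-\xi)P_\xi-(n_\xi/n)P,\qquad P|_{\xi=0}=0 .
\]
Regard this as a linear equation with given coefficients, and note that
$n_\xi>0$. For $\delta=1/(2p+2)$ the function $a(s')(2-\xi/\delta)$ is a
supersolution on $[0,\delta]$, because $-2p+(1-\delta)/\delta>0$. A multiple of
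it, independent of $s$, exceeds $P$ at $s'=s_1$. The same holds at $\xi=\delta$
by (\ref{Gmid}), since $n\ge1$ there. This gives (\ref{Gall}) for
$\xi\le\delta$.

The function $a(s')\xi^M$ is a supersolution of the equation for $G$ wherever
$M-p-M(M+u)/\xi>0$. This holds for all $\xi$ larger than a fixed $R$. At $\xi=R$
we use (\ref{Gmid}). At $s'=s_1$ and at infinity we use $G\le C(1+\xi)$ and
$M>1$. Comparison gives (\ref{Gall}) for $\xi\ge R$, and (\ref{Gmid}) covers
$[\delta,R]$.

\emph{Proof of (\ref{Dbound}).} We have $\omega'/\omega\ge-\alpha$, so
\[
\mathcal P(\omega\xi^2)=\omega\xi^2\Big[\frac{\omega'}\omega+1
-\frac{4+2\bar u}\xi\Big]>0
\]
for $\xi\ge\xi_1$ if $\xi_1$ is large. Since $|D|\le C\xi$, comparison gives
$|D|\le C\mathcal M\omega\xi^2$ there.

By (\ref{main}), for large $s$ and $|d|\le1$ both $f_1(s)$ and $f_2(s+d)$ lie
between $\tilde f$ and $1.2\tilde f$. Then (\ref{vbound}) gives
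\begin{equation}\label{ubar}
-0.1\le\bar u+\frac2{1+y}\le C\eps\frac y{1+y},\qquad\xi\le1 .
\end{equation}
The function $B$ satisfies
\[
B'=\frac y{(1+y)^2},\qquad yB''+\frac{y-1}{y+1}B'=0,\qquad
\frac{y^2}{2(1+y)^2}\le B\le\frac{y^2}{1+y}.
\]
For $\Psi=\omega s^{-1/2}B(y)(1-\sqrt\xi)$ we therefore get
\begin{align*}
\frac{\mathcal P\Psi}{\omega s^{-1/2}}
={}&\Big(\frac{\omega'}\omega-\frac1{2s}-1\Big)(1-\sqrt\xi)B
+(1-\sqrt\xi)\Big[\xi-\tilde f'y-\bar u-\frac2{1+y}\Big]\frac{B'}{\tilde f}\\
&+\frac B{2\sqrt\xi}\Big[\frac12-\xi+\bar u+\frac{2yB'}B\Big].
\end{align*}
The first term is at least $-3B$. By $\tilde f'\le0$ and (\ref{ubar}), the
second is at least
\[
-C\ell\,\frac{y^2}{(1+y)^3}\ge-C\ell\,\tilde f^{1/2}\frac{B}{\sqrt\xi}.
\]
Since $yB'/B\ge1/(1+y)$, the third is at least $(0.4-\xi)B/(2\sqrt\xi)$. As
$\ell\tilde f^{1/2}\to0$, we have $\mathcal P\Psi>0$ for
$0<\xi\le\xi_0=10^{-3}$ and $s\ge s_1$.

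Both $D$ and $\Psi$ vanish at $\xi=0$. At $s=s_1$ we have
$|D|\le C\xi^2\le C\Psi$. At $\xi=\xi_0$ we have $B\asymp\ell\asymp\sqrt s$, so
$|D|\le C\mathcal M\Psi$. Comparison gives $|D|\le C\mathcal M\Psi$ for
$\xi\le\xi_0$. Finally $s^{-1/2}B\le C$ for $\xi\le\xi_0$ and
$s^{-1/2}B\ge1/C$ for $\xi\ge\xi_0$. The bounds in the three regions thus
combine into (\ref{Dbound}).

\begin{thebibliography}{99}
\bibitem{KS} E.F. Keller, L.A. Segel, J. Theor. Biol. 26 (1970) 399.
\bibitem{SC} C. Sire, P.-H. Chavanis, Phys. Rev. E 66 (2002) 046133.
\bibitem{Wei} D. Wei, J. Funct. Anal. 274 (2018) 388.
\bibitem{BC} F. Buseghin, C. Collot, Classification of the dynamics of radial
solutions to the 2D parabolic-elliptic Keller--Segel system, arXiv:2606.20870.
\bibitem{HV} M.A. Herrero, J.J.L. Vel\'azquez, Math. Ann. 306 (1996) 583.
\bibitem{V} J.J.L. Vel\'azquez, SIAM J. Appl. Math. 62 (2002) 1581.
\bibitem{L} P.M. Lushnikov, Critical chemotactic collapse, Phys. Lett. A 374
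(2010) 1678; arXiv:0909.2690.
\bibitem{RS} P. Rapha\"el, R. Schweyer, Math. Ann. 359 (2014) 267.
\bibitem{CGMN} C. Collot, T.-E. Ghoul, N. Masmoudi, V.T. Nguyen, Comm. Pure
Appl. Math. 75 (2022) 1419; arXiv:1912.00721.
\bibitem{BDPM} F. Buseghin, J. D\'avila, M. del Pino, M. Musso, Existence of
finite time blow-up in Keller--Segel system, arXiv:2312.01475.
\bibitem{M} N. Mizoguchi, Comm. Pure Appl. Math. 75 (2022) 1870.
\bibitem{DLV} S.A. Dyachenko, P.M. Lushnikov, N. Vladimirova, Nonlinearity 26
(2013) 3011; arXiv:1301.5604.
\bibitem{BZ} P. Biler, J. Zienkiewicz, Blowing up radial solutions in the
minimal Keller--Segel model of chemotaxis, arXiv:1807.02633.
\bibitem{DPW} J. D\'avila, M. del Pino, J. Wei, Invent. Math. 219 (2020) 345.
\bibitem{Lie} G.M. Lieberman, Second Order Parabolic Differential Equations,
World Scientific, 1996.
\bibitem{An} S. Angenent, J. Reine Angew. Math. 390 (1988) 79.
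\bibitem{CP} X.-Y. Chen, P. Pol\'a\v{c}ik, J. Reine Angew. Math. 472 (1996) 17.
\bibitem{Se} T. Senba, Nonlinear Anal. 66 (2007) 1817.
\bibitem{DLOS} S.I. Dejak, P.M. Lushnikov, Yu.N. Ovchinnikov, I.M. Sigal,
Physica D 241 (2012) 1245; arXiv:1110.6393.
\end{thebibliography}

\end{document}
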